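\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Correlations in Chaotic Eigenfunctions from Paths of Heisenberg Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spatial correlations of chaotic eigenfunctions at large separation are expected to be given by a sum over classical paths. Outside of exactly solvable cases, such sums have been justified only for path lengths of order $\ln(1/\hbar)$, which is far too short to resolve energy levels. For a particle on any closed surface of variable negative curvature, we prove that the sum is accurate in mean square at all lengths small compared with the Heisenberg length, which is of order $1/\hbar$. At the Heisenberg length it fails, and we compute the limiting error exactly. We then derive a corrected formula, containing one new classical constant, which holds out to any fixed multiple of the Heisenberg length. It resolves an arbitrarily small fraction of the mean level spacing, and reproduces the eigenfunctions of isolated levels.
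\end{abstract}

\maketitle

The high-lying eigenfunctions of a classically chaotic system are usually modeled as gaussian random functions, and such a model is fixed by its two-point correlation function. Berry's microcanonical formula \cite{berry} gives this function at short distances. Hortikar and Srednicki \cite{hs} argued that at classical distances it is given by the imaginary part of Gutzwiller's Green's function \cite{gutz}, a sum over classical paths. Later work has refined both descriptions \cite{tl,bs,ur}. We will be concerned with the accuracy of the path sum when it is taken far enough to distinguish one eigenfunction from the next.

Consider a free particle on a closed, connected, oriented surface $M$ of area $V$ and genus $g$. The metric is smooth, and its curvature obeys $-\kappa_2^2\le K\le-\kappa_1^2<0$ but is otherwise arbitrary. We set $\hbar=2m=1$, so that $H=-\Delta$, with eigenvalues $k_\alpha^2$ and real orthonormal eigenfunctions $\psi_\alpha$. The correlation function of the levels in a window of width $1/L$ about the wave number $k$ is
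\begin{equation}
C_L(q_2,q_1|k)=\frac{2\pi}{Vk}\sum_\alpha\delta_L(k-k_\alpha)\,\psi_\alpha(q_2)\psi_\alpha(q_1),
\qquad \delta_L(t)=\frac{L\,e^{-L^2t^2/2}}{\sqrt{2\pi}} .
\label{exact}
\end{equation}
We compare it with the absolutely convergent classical sum
\begin{equation}
\overline C{}^{\,\sigma}_L(q_2,q_1|k)=\frac1V\sum_{\rm paths}
\Big(\frac{2}{\pi kJ_{\rm p}}\Big)^{1/2}
\cos\Big[\Big(k-\frac{\sigma}{2k}\Big)r_{\rm p}-\frac\pi4\Big]\,e^{-r_{\rm p}^2/2L^2}.
\label{sum}
\end{equation}
Here the paths are the geodesics from $q_1$ to $q_2$, $r_{\rm p}$ is the length, and $J_{\rm p}$ is the final value of the solution of $J''+KJ=0$ with $J(0)=0$, $J'(0)=1$. The formula of ref.~\cite{hs}, smoothed over the window, is the case $\sigma=0$. The mean spacing of the $k_\alpha$ is $2\pi/Vk$, so levels are resolved only when $L$ reaches the Heisenberg length $Vk$.

The number of paths grows exponentially with length, and the sum of the errors of the individual terms does too. For this reason, rigorous treatments of the two-point function and the propagator in variable curvature \cite{berard,keeler,cg,blair}, and of the trace formula for nonlinear chaotic systems \cite{faure,moy}, stop at $L=O(\ln k)$. Faure and Tsujii \cite{ft} proved that the leading zeros of the related periodic-orbit zeta function approach the real $k$ axis, but did not identify them with the quantum levels. An exact correspondence is available in constant curvature \cite{selberg,dfg}. Numerical and formal studies suggest that path sums work for much longer than logarithmic times \cite{th,kaplan}, with errors in two dimensions of the order of the level spacing \cite{pr,ps}, and corrections have been computed formally orbit by orbit \cite{ga,vr}. To our knowledge, no power of $k$ has been reached rigorously in variable curvature.

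Our goal is to reach the Heisenberg length and pass it. Define the relative error by
\begin{equation}
{\cal E}_\sigma^2=\int_{k_0}^{k_0+1}\!dk\,\|\overline C{}^{\,\sigma}_L-C_L\|^2\Big/\int_{k_0}^{k_0+1}\!dk\,\|C_L\|^2 ,
\end{equation}
where the norm is that of $L^2(M\times M)$. We will prove that, for large $k_0$,
\begin{equation}
{\cal E}_0\lesssim L/k_0+k_0^{-1/2}\qquad (1\le L\le k_0),
\label{resA}
\end{equation}
and that, for $L=\tau k_0$ with any fixed $\tau>0$ and any real $\sigma$,
\begin{equation}
\lim_{k_0\to\infty}{\cal E}_\sigma^2=2\Big[1-e^{-(\mu-\sigma)^2\tau^2/16}\Big],
\qquad
\mu=\frac{\pi(g-1)}{V}+\frac14\langle v^2\rangle .
\label{resB}
\end{equation}
The brackets denote the microcanonical average. The function $v$ on the energy shell is given by the bounded solution, with $u>0$, of
\begin{equation}
u'=-u^2-K,\qquad u_1'=-3uu_1-NK,\qquad v'=-uv+u_1
\label{ode}
\end{equation}
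along each geodesic, where $N$ is the unit normal derivative. Thus the original formula is asymptotically exact for $L=o(k)$, and $\sigma=\mu$ is the only choice that remains so at and beyond the Heisenberg length. Throughout, $\lesssim$, $\asymp$ and $O(\cdot)$ involve constants that may depend on the surface and on fixed auxiliary choices, but not on the wave number or on $q_1$.

We use two standard theorems. The geodesic flow is ergodic \cite{hopf}, and the number of levels below $k$ is \cite{dg,berard}
\begin{equation}
Vk^2/4\pi+o(k).
\label{weyl}
\end{equation}

The derivation proceeds through the Green's function $G=(\zeta^2+\Delta)^{-1}$, with $\zeta=k+i\eta$, $k$ large, and $0<\eta<2\kappa_2$. Let $\widetilde M$ be the universal cover of $M$, and $\Gamma$ its group of deck transformations. The paths from $q_1$ to $q_2=y$ correspond to the images $x\in\widetilde M$ of $q_1$. In polar coordinates about $x$ the metric is $dr_x^2+J_x^2d\omega^2$, and $J_x(y)=J_y(x)$. The semiclassical Green's function is
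\begin{equation}
\overline G={\cal N}\sum_xe_x(y),\qquad e_x=J_x^{-1/2}e^{i\zeta r_x},\qquad
{\cal N}=-\frac{e^{i\pi/4}}{(8\pi\zeta)^{1/2}} .
\label{gbar}
\end{equation}
Away from its source, each term obeys
\begin{equation}
(\Delta+\zeta^2)e_x=w_xe_x,\qquad w_x=J_x^{1/2}\Delta J_x^{-1/2}.
\label{w}
\end{equation}
The sum in eq.~(\ref{gbar}) is small only because of cancellations, and we must show that the path-dependent factor $w_x$ cannot spoil them. We will write both sums in terms of a single distribution $\nu$ of incoming directions, and prove that $\nu$ is no larger than the wave it produces. In constant curvature $\nu$ is the analogue of Helgason's boundary distribution \cite{helg}, whose regularity was studied in refs.~\cite{otal,br}.

Let us first collect the geometry that we need. Put $u=\partial_r\ln J$, $N=J^{-1}\partial_\omega$, $u_m=N^mu$, and $v_m=N^m\ln J$. By comparison with constant curvature, $\kappa_1\le u\le\kappa_2\coth\kappa_2r$. Since $[\partial_r,N]=-uN$, the functions $u$, $u_1$ and $v=v_1$ satisfy eq.~(\ref{ode}). In general $u_m$ and $v_m$ satisfy linear equations with damping rates $(m+2)u$ and $mu$. The sources are polynomials in the derivatives of $K$ and in the preceding members of the list $u,u_1,v_1,u_2,v_2,\ldots$. By induction, starting from $r=1$, all derivatives of $r_x$ and $\ln J_x$ of order one or more are uniformly bounded for $r_x\ge1$.

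Fix an origin $o\in\widetilde M$. Let $x$ have polar coordinates $(\rho,\theta)$ about $o$, and write $J=J_x(o)$. Since $\partial_\rho J\ge\kappa_1J$, the region $J\le t$ has area at most $2\pi t/\kappa_1$. The images of $q_1$ are uniformly separated and $\nabla\ln J$ is bounded, so
\begin{equation}
\#\{x:J\le t\}\lesssim t\qquad(t\ge1).
\label{count}
\end{equation}
As $J\lesssim e^{\kappa_2\rho}$, eq.~(\ref{gbar}) converges absolutely for $\eta>\kappa_2/2$. We also note that $|\partial_\theta J^{-1}|=|v|\lesssim1$. Hence $J$ changes by at most a factor of two over an angle that is a small multiple of $1/J$.

Now let $y$ range over a fixed ball about $o$, let $x$ be distant, and define
\begin{equation}
\Phi_x(y)=r_x(y)-r_x(o),\qquad a_x(y)=[J_x(o)/J_x(y)]^{1/2}.
\end{equation}
The signed angle $\beta(y)$ at $x$ between the directions to $o$ and to $y$ has gradient $N/J_x$, so it is $O(1/J)$ together with its derivatives. The first variation of length gives
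\begin{equation}
\partial_\rho\Phi_x=\cos\beta-1,\qquad \partial_\theta\Phi_x=\pm J\sin\beta .
\label{var}
\end{equation}
Also $\partial_\rho\ln a_x^2=\Delta r_o(x)-\Delta r_y(x)+O(\beta)$. Moving $y$ at unit speed changes $r_y$ at the rate $-\cos\omega$, where $\omega$ is the polar angle about $y$, and $\Delta\cos\omega=N^2\cos\omega=O(1/J)$. Therefore $\partial_\rho\ln a_x=O(1/J)$. Integrating to $\rho=\infty$, we obtain limits $\Phi_\theta$ and $a_\theta$ with
\begin{equation}
\Phi_x-\Phi_\theta=O(J^{-2}),\qquad \ln a_x-\ln a_\theta=O(J^{-1}).
\label{lim}
\end{equation}
The first estimate holds for all $y$-derivatives as well. So does the second, if we weaken it to $O(J^{-9/10})$. This follows from the interpolation inequality: a function of size $\epsilon$ whose derivatives are all bounded has derivatives of size $\epsilon^h$, for any $h<1$.

The angle $\theta$ labels a point at infinity, and $\Phi_\theta$ is its Busemann function. Taking the gradient of eq.~(\ref{var}) and passing to the limit shows that $\Phi_\theta$ and its $y$-derivatives are continuously differentiable in $\theta$, with
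\begin{equation}
p_\theta\equiv\partial_\theta\Phi_\theta,\qquad \nabla p_\theta=a_\theta^2N_\theta,\qquad p_\theta(o)=0,
\label{p}
\end{equation}
where $N_\theta$ is a unit normal to $\nabla\Phi_\theta$. So the unit vector $\nabla\Phi_\theta(y)$ turns at the rate $a_\theta(y)^2$. It makes one full turn, since it does so at $y=o$. It follows that
\begin{equation}
|\nabla\Phi_\theta-\nabla\Phi_{\theta'}|\asymp|\theta-\theta'|,\qquad
\int d\theta\,a_\theta^2=2\pi,\qquad
\Big|\frac{d(\gamma^{-1}\theta)}{d\theta}\Big|=a_\theta(\gamma o)^2
\label{turn}
\end{equation}
for $\gamma\in\Gamma$, and that the microcanonical measure is $a_\theta^2\,dy\,d\theta/2\pi V$.

The amplitude $a_\theta$ is H\"older continuous in $\theta$ with every exponent below one. This is a form of a result of Hurder and Katok \cite{hk}, and can be seen directly. Suppose it holds with exponent $h<1$, as it does for $h=0$. By eq.~(\ref{lim}), $\ln a_x(y)$ then varies by $O(J^{-h})$ as $x$ moves over a unit ball. By interpolation its $x$-gradient is $O(J^{-h+\epsilon})$. Connect two directions an angle $t$ apart by an arc of constant $\rho$ on which $J\asymp t^{-1/(2-h)}$. The two values of $\ln a_\theta$ differ by $O(J^{-1}+tJ^{1-h+\epsilon})$, which gives every exponent below $1/(2-h)$. Iteration drives $h$ to one. We will call $b_\theta(y)$ \emph{admissible} if, on each ball, it and all its $y$-derivatives are bounded and H\"older continuous in $\theta$ with exponent $9/10$. By interpolation, $a_\theta$ and $w_\theta=\Delta a_\theta/a_\theta$ are admissible.

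We need one estimate far from the origin. If $y$ lies on the ray from $o$ in the direction $\theta$, and $J_o(y)=\Lambda$ is large, then
\begin{equation}
a_\theta^2\asymp\Lambda,\qquad |p_\theta|\lesssim\Lambda
\label{far}
\end{equation}
within any fixed distance of $y$, uniformly in $\Lambda$. Indeed, $a_\theta(y)^2$ is the value at $o$ of a solution of Jacobi's equation which starts at $y$ with value one and slope of order one. One unit along, both this solution and $J_y$ have value and slope of order one, and they stay comparable because $K<0$. The rest follows since $\nabla\ln a_\theta$ is bounded everywhere and $p_\theta$ vanishes on the ray.

It follows that $(\Phi_\theta,p_\theta)$ are global coordinates on $\widetilde M$, with $d\Phi\,dp=a_\theta^2\,dy$. For $p_\theta$ is constant along the gradient lines of $\Phi_\theta$ and strictly monotonic along its level curves. By eqs.~(\ref{p},\ref{far}) it reaches values of order $\pm\Lambda$ within unit distance of $y$. Thus the coordinates cover the plane, and a bounded range of them lies in a ball that is independent of $\theta$.

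We turn next to superpositions of the waves $e_\theta=a_\theta e^{i\zeta\Phi_\theta}$. Fix $s=4/5$, and for functions on the circle define
\begin{equation}
\|\phi\|_+^2=k\int|\phi|^2+k^{1-2s}[\phi]^2,\qquad
[\phi]^2=\iint d\theta\,d\theta'\,\frac{|\phi(\theta)-\phi(\theta')|^2}{|\theta-\theta'|^{1+2s}} .
\label{norm}
\end{equation}
In Fourier components, $\|\phi\|_+^2\asymp k\sum_n(1+|n/k|^{2s})|\phi_n|^2$. The Schwarz inequality then gives
\begin{equation}
|\phi(\theta)|\lesssim\|\phi\|_+,\qquad
|\phi(\theta)-\phi(\theta')|\lesssim|k(\theta-\theta')|^{3/10}\|\phi\|_+ .
\label{sob}
\end{equation}
If $|F|\le1$ and $|F(\theta)-F(\theta')|\le|\ell(\theta-\theta')|^{9/10}$, the definition gives
\begin{equation}
[F\phi]^2\lesssim[\phi]^2+\ell^{2s}\int|\phi|^2 ,
\label{mult}
\end{equation}
and the same is true with all integrals restricted to an arc. Let $\|\nu\|_-$ be the dual norm on distributions. The underlying Hilbert spaces do not depend on $k$.

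For admissible $b$, let $P_b\nu(y)$ be the result of applying $\nu$ to $b_\theta(y)e_\theta(y)$. Then on any fixed ball $B$,
\begin{equation}
\|P_b\nu\|_{L^2(B)}\lesssim\|\nu\|_- .
\label{upper}
\end{equation}
To prove this, consider the transposed operator, which has the form $Sf(\theta)=\int dy\,c_\theta e^{ik\Phi_\theta}f$ with $c_\theta$ smoothly cut off to a fixed ball. By eq.~(\ref{turn}), two integrations by parts in $y$ bound the kernel of $SS^\dagger$ by a constant times $(1+k|\theta-\theta'|)^{-2}\sup\|c_\theta\|_{C^2}^2$. Schur's test then shows that $S$ has $L^2$ norm $O(k^{-1/2}\sup\|c_\theta\|_{C^2})$. For $|kt|\le1$, the difference $Sf(\theta+t)-Sf(\theta)$ has the same form, with amplitude $c_{\theta+t}e^{ik(\Phi_{\theta+t}-\Phi_\theta)}-c_\theta=O(|kt|^{9/10})$. Hence
\begin{equation}
k\int d\theta\,|Sf(\theta+t)-Sf(\theta)|^2\lesssim\min(1,|kt|)^{9/5}\|f\|^2 .
\label{shift}
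\end{equation}
Integrating against $k^{-2s}|t|^{-1-2s}dt$ gives $\|Sf\|_+\lesssim\|f\|$, which is eq.~(\ref{upper}).

The central step is a converse. For $\gamma\in\Gamma$ define the bounded operator
\begin{equation}
U_\gamma\phi(\theta)=\phi(\gamma\theta)/e_{\gamma\theta}(\gamma o),
\end{equation}
and write $\nu U_\gamma$ for the distribution $\phi\mapsto\nu(U_\gamma\phi)$. We claim that there are a ball $B$ and finitely many $\gamma_j\in\Gamma$ such that, for all large $k$ and every $\nu$ of finite norm,
\begin{equation}
\|\nu\|_-\lesssim\|P_1\nu\|_{L^2(B)}+\sum_j\|\nu-\nu U_{\gamma_j}\|_- .
\label{lower}
\end{equation}
We must bound $\nu(\phi)$ for $\|\phi\|_+\le1$. We choose a large constant $\Lambda$, and treat separately the Fourier components of $\phi$ above and below $\Lambda k$.

Suppose first that $\phi$ contains only $|n|>\Lambda k$, so that $k\int|\phi|^2\lesssim\Lambda^{-2s}$. We use the group to magnify it, in the manner of a Lasota--Yorke inequality with a frequency-dependent norm \cite{ly,dolg}. Cover the circle by $O(\Lambda)$ evenly spaced arcs $I_j$, whose length is a small fixed multiple of $1/\Lambda$. Take a partition of unity $\chi_j$ supported in the middle halves of the arcs, with $|\chi_j'|\lesssim\Lambda$. On the central ray of $I_j$ find the point with $J_o=\Lambda$, and choose $\gamma_j$ so that $\gamma_jo$ is within one diameter of $M$ from it.

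Eq.~(\ref{far}) now holds at $\gamma_jo$ for all $\theta\in I_j$, and $\Phi_\theta(\gamma_jo)$ is bounded above. Hence $F_j=\chi_j/e_\theta(\gamma_jo)$ is $O(\Lambda^{-1/2})$ times a function to which eq.~(\ref{mult}) applies with $\ell=\Lambda k$. (The H\"older constant of $a_\theta(\gamma_jo)$ depends on $\Lambda$, but is absorbed by taking $k$ large.) We have $U_{\gamma_j}\chi_j\phi=(F_j\phi)\circ\gamma_j$, and by eq.~(\ref{turn}) the map $\gamma_j^{-1}$ stretches $I_j$ by a factor of order $\Lambda$. Stretching multiplies the two terms of eq.~(\ref{norm}) by $O(\Lambda)$ and $O(\Lambda^{1-2s})$. Pairs with one point outside the stretched arc contribute only when they are a distance of order one apart, and are covered by the first term. Therefore
\begin{equation}
\|U_{\gamma_j}\chi_j\phi\|_+^2\lesssim k\int_{I_j}|\phi|^2+\Lambda^{-2s}k^{1-2s}[\phi]^2_{I_j},
\end{equation}
with a constant independent of $\Lambda$. The sum over $j$ is $O(\Lambda^{-2s})$, and there are $O(\Lambda)$ terms, so
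\begin{equation}
\sum_j\|U_{\gamma_j}\chi_j\phi\|_+\lesssim\Lambda^{1/2-s}.
\label{gain}
\end{equation}
We fix $\Lambda$ so that this sum is below $1/4$. Writing $\nu(\chi_j\phi)=\nu(U_{\gamma_j}\chi_j\phi)+(\nu-\nu U_{\gamma_j})(\chi_j\phi)$, we get
\begin{equation}
|\nu(\phi)|\le\tfrac14\|\nu\|_-+O\Big(\sum_j\|\nu-\nu U_{\gamma_j}\|_-\Big).
\label{high}
\end{equation}

Suppose instead that $\phi$ contains only $|n|\le\Lambda k$. Then $\nu(\phi)$ can be read off from the wave. Take smooth, compactly supported $m_1$ and $m_2$, with $\int m_1=1$ and $m_2=1$ on $[-\Lambda,\Lambda]$, and set
\begin{equation}
f(y)=\frac{k}{2\pi}\int d\theta'\,\phi(\theta')\,m_1(\Phi_{\theta'})\,m_2(p_{\theta'})\,a_{\theta'}e^{-i\zeta\Phi_{\theta'}} .
\end{equation}
This is supported in a fixed ball $B$, and our bound on $S$ gives $\|f\|\lesssim1$. The function $\widetilde\phi(\theta)=\int dy\,e_\theta f$ is obtained from $\phi$ by a kernel ${\cal K}(\theta,\theta')$. As before, $|{\cal K}|\lesssim k(1+|z|)^{-2}$, where $z=k(\theta-\theta')$. For bounded $z$ we have $\zeta(\Phi_\theta-\Phi_{\theta'})\to zp_{\theta'}$ and $a_\theta a_{\theta'}dy\to d\Phi\,dp$, uniformly as $k\to\infty$. Thus
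\begin{equation}
k^{-1}{\cal K}\to\int\frac{dp}{2\pi}\,m_2(p)\,e^{izp}.
\end{equation}
By Schur's test, ${\cal K}$ differs from the Fourier multiplier $m_2(n/k)$ by an operator whose $L^2$ norm tends to zero. That multiplier leaves $\phi$ unchanged, so $k\int|\widetilde\phi-\phi|^2\to0$. Both $\phi$ and $\widetilde\phi$ obey the bound (\ref{shift}), and dominated convergence in the variable $kt$ gives $\|\widetilde\phi-\phi\|_+\to0$, uniformly in $\phi$. Since $\nu(\widetilde\phi)=\int fP_1\nu$, we find for large $k$ that
\begin{equation}
|\nu(\phi)|\le\tfrac14\|\nu\|_-+O\big(\|P_1\nu\|_{L^2(B)}\big).
\end{equation}
Together with eq.~(\ref{high}), this proves eq.~(\ref{lower}).

We now apply these bounds to the path sum. For $\eta>\kappa_2/2$ let
\begin{equation}
\nu={\cal N}\sum_{x:\,\rho\ge1}e_x(o)\,\delta_{\theta(x)} .
\end{equation}
We write ${\cal R}$ for any remainder which is analytic in $\zeta$ throughout $0<\eta<2\kappa_2$ and has norm $O(k^{-1/4})$ there. If $b_\theta$ is admissible and $b_x=b_{\theta(x)}+O(J^{-9/10})$ is bounded, then
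\begin{equation}
{\cal N}\sum_xb_xe_x=P_b\nu+{\cal R}\quad\hbox{in }L^2(B),
\qquad \nu-\nu U_\gamma={\cal R}.
\label{rem}
\end{equation}
For the first relation we use $e_x=e_x(o)a_xe^{i\zeta\Phi_x}$ and eq.~(\ref{lim}). For the second we relabel the images. The term of $\nu(U_\gamma\phi)$ belonging to $x$ is then ${\cal N}e_x(\gamma o)\phi(\theta')/e_{\theta'}(\gamma o)$, where $\theta'$ is the end of the ray from $\gamma o$ through $x$. At $\gamma o$ we have $\nabla\Phi_{\theta'}=\nabla\Phi_x$, so eqs.~(\ref{lim},\ref{turn}) give $\theta'-\theta(x)=O(J^{-2})$, and we can apply eq.~(\ref{sob}). In both relations the boundedly many nearby images contribute $O(k^{-1/2})$. The others contribute, term by term, at most a constant times
\begin{equation}
k^{-1/2}\sum_xJ^{-1/2}\Big[\min(1,kJ^{-2})^{3/10}+J^{-9/10}\Big]\lesssim k^{-1/4},
\end{equation}
by eq.~(\ref{count}). This series converges without any help from the damping $e^{-\eta r}$.

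To get the correct singularity at the source, let $Z=-\frac i4H_0^{(1)}(\zeta r)$, and let $Z_\infty={\cal N}r^{-1/2}e^{i\zeta r}$ be its asymptotic form. Define $\widetilde G$ by replacing each term of $\overline G$ with $(r/J_x)^{1/2}[\chi_0Z+(1-\chi_0)Z_\infty]$, where $\chi_0(r)$ falls smoothly from one at $r=1$ to zero at $r=2$. Since $|Z-Z_\infty|\lesssim(kr)^{-1/2}\min(1,1/kr)$, the difference $\widetilde G-\overline G$ is a finite sum with $L^2$ norm $O(1/k)$. The factor $A=(r/J_x)^{1/2}$ is smooth, and for radial $Y$ we have $\Delta(AY)=A(Y''+Y'/r)+Y\Delta A$. So for $r\le2$ the operator $\Delta+\zeta^2$ turns a modified term into $\delta_x+O((kr)^{-1/2})$, while for $r>2$ eq.~(\ref{w}) applies.

Take a smooth, compactly supported $\chi$ with $\sum_\gamma\chi\circ\gamma=1$, and enlarge $B$ to contain its support. Let $\Pi f=\sum_\gamma f\circ\gamma$, and $Q_b=\Pi P_{\chi b}$. Eq.~(\ref{rem}) gives
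\begin{equation}
(\Delta+\zeta^2)\widetilde G=\delta_{q_1}+Q_w\nu+{\cal R}
\label{pde}
\end{equation}
on $M$. The pair $(\widetilde G,\nu)$ therefore solves the linear system
\begin{equation}
\widetilde G-GQ_w\nu=G\delta_{q_1}+G{\cal R},\qquad
(\widetilde G-P_1\nu)|_B={\cal R},\qquad
\nu-\nu U_{\gamma_j}={\cal R}.
\label{system}
\end{equation}
The operator norm of $G$ is at most $1/2k\eta$. By eqs.~(\ref{upper},\ref{lower}), there is a constant $c_0$ such that, for $k\eta>c_0$ and large $k$, the norm of \emph{any} pair is at most a constant times the norm of the left-hand sides it produces in eq.~(\ref{system}).

This allows us to continue the solution down to $k\eta>c_0$. Write the system as ${\cal A}(\zeta)\xi={\cal F}(\zeta)$, where ${\cal A}$ and ${\cal F}$ are analytic and ${\cal A}$ is bounded below. Near any point $\zeta_1$ of the region, ${\cal B}=[{\cal A}(\zeta_1)^\dagger{\cal A}(\zeta)]^{-1}{\cal A}(\zeta_1)^\dagger$ is an analytic left inverse. The system is solvable exactly when ${\cal ABF}={\cal F}$. This analytic identity holds for $\eta>\kappa_2/2$, and so it spreads through the connected region. Thus $\nu$ and $\overline G$ continue analytically, and
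\begin{equation}
\|\nu\|_-\lesssim\|G\delta_{q_1}\|+k^{-1/4},\qquad
\Big\|\int dq_1\,f(q_1)\,\nu\Big\|_-\lesssim\|f\|_{L^2(M)} .
\label{nubound}
\end{equation}
The second bound comes from integrating eq.~(\ref{system}) against $f$. Returning to the first equation of the system, we obtain
\begin{equation}
\|\overline G-G\|\lesssim\frac{\|G\|+k^{-1/4}}{k\eta}+\frac1k\qquad(k\eta>c_0).
\label{green}
\end{equation}
Here and below, the norms of kernels are those of $L^2(M\times M)$. We have $\|G\|^2=\sum_\alpha|\zeta^2-k_\alpha^2|^{-2}$, and there are $O(1+k)$ levels per unit interval, so
\begin{equation}
\int_{k_0}^{k_0+1}dk\,\|G\|^2\lesssim1/k_0\eta .
\label{mean}
\end{equation}

Eq.~(\ref{green}) gives no small error when $\eta$ is of the order of the level spacing. In that regime we must keep the mean value of $w$. Both $w_\theta$ and $\nabla\ln a_\theta$ are limits of quantities that do not involve $o$, and so they define functions on the energy shell of $M$. Applying $\Delta$ to $\int d\theta\,a_\theta^2=2\pi$ gives $\int d\theta\,(a_\theta\Delta a_\theta+|\nabla a_\theta|^2)=0$. Hence
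\begin{equation}
-\langle w\rangle=\langle|\nabla\ln a|^2\rangle=\tfrac14\langle u^2+v^2\rangle=\mu .
\end{equation}
The last step uses $\langle u^2\rangle=-\langle K\rangle=4\pi(g-1)/V$, which follows from eq.~(\ref{ode}) and the Gauss--Bonnet theorem. Let $G_\mu=(\zeta^2+\mu+\Delta)^{-1}$. We claim that, with $k_0\eta\ge4c_0$ held fixed,
\begin{equation}
\lim_{k_0\to\infty}\int_{|k-k_0|\le2}dk\,\|\overline G-G_\mu\|^2=0 .
\label{greenmu}
\end{equation}

Eqs.~(\ref{pde},\ref{system}) give $\overline G-G_\mu=G_\mu Q_{w+\mu}\nu+O(k^{-1/4})$. As in the proof of quantum ergodicity \cite{qe}, we replace $w+\mu$ by its average over a long but fixed time $T$. Let $X=\nabla\Phi_\theta\cdot\nabla$ generate the geodesic flow $\varphi_t$. Then $w+\mu=b+XW$, where
\begin{equation}
b=\frac1T\int_0^Tdt\,(w+\mu)\circ\varphi_{-t},\qquad
W=\int_0^Tdt\,\Big(1-\frac tT\Big)(w+\mu)\circ\varphi_{-t}.
\end{equation}
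Both are admissible, and ergodicity implies $\langle b^2\rangle\to0$ as $T\to\infty$.

Consider $XW$ first. For any $f$ we have $(\Delta+\zeta^2)(fe_\theta)=[2i\zeta Xf+a_\theta^{-1}\Delta(a_\theta f)]e_\theta$. With $f=\chi W$, this and eq.~(\ref{upper}) give
\begin{equation}
(\Delta+\zeta^2+\mu)Q_W\nu=2i\zeta\,(Q_{XW}\nu+\Pi P_{WX\chi}\nu)+O(\|\nu\|_-).
\end{equation}
Where the path sum converges, eq.~(\ref{rem}) shows that $P_{WX\chi}\nu$ equals, up to ${\cal R}$, the scalar product of $\nabla\chi$ with the $\Gamma$-invariant vector field ${\cal N}\sum_xW(y,\nabla r_x)e_x\nabla r_x$. This product is annihilated by $\Pi$, because $\sum_\gamma\chi\circ\gamma$ is constant. So $\Pi P_{WX\chi}\nu={\cal R}$, an identity which survives continuation. Thus $G_\mu Q_{XW}\nu=O(\|\nu\|_-/k+k^{-1/4})$, and this vanishes in mean square by eqs.~(\ref{nubound},\ref{mean}).

For the term with $b$, the second bound in eq.~(\ref{nubound}) lets us estimate the kernel by the Hilbert--Schmidt norm of $G_\mu Q_b$:
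\begin{equation}
\|G_\mu Q_b\nu\|^2\lesssim\sum_\alpha\frac{\|\phi_\alpha\|_+^2}{|\zeta^2+\mu-k_\alpha^2|^2},
\qquad \phi_\alpha(\theta)=\int dy\,\chi b_\theta e_\theta\psi_\alpha .
\label{hsnorm}
\end{equation}
We may set $k=k_0$ in the definition of the norm. Parseval's identity in $\alpha$, followed by eq.~(\ref{mult}) at each $y$, gives
\begin{equation}
\sum_\alpha\big(\|\phi_\alpha\|_+^2+\|\partial_k\phi_\alpha\|_+^2\big)\lesssim k_0\big[\langle b^2\rangle+o(1)\big],
\label{pars}
\end{equation}
where the constant is independent of $T$, and $o(1)$ refers to $k_0\to\infty$ at fixed $T$. The maximum of $\|\phi_\alpha\|_+^2$ over $|k-k_0|\le2$ is at most a constant times the $k$-integral of the corresponding term of eq.~(\ref{pars}). Also $\int dk\,|\zeta^2+\mu-k_\alpha^2|^{-2}\lesssim1/k_0$ for every $\alpha$. The integral of eq.~(\ref{hsnorm}) is therefore $O(\langle b^2\rangle)+o(1)$. Taking $k_0\to\infty$ and then $T\to\infty$ proves eq.~(\ref{greenmu}).

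It remains to pass from Green's functions to correlation functions. Let $k$ now be the real wave number in eq.~(\ref{sum}), and put $k'=k-\sigma/2k$. Integration term by term along ${\rm Im}\,\zeta=\kappa_2$ gives
\begin{align}
\overline C{}^{\,\sigma}_L&=-\frac4V\,{\rm Im}\int d\zeta\,\delta_L(\zeta-k')\,(\zeta/k)^{1/2}\,\overline G,\\
C_L&=-\frac4V\,{\rm Im}\int d\zeta\,\delta_L(\zeta-k)\,(\zeta/k)\,G,
\end{align}
the second up to exponentially small terms from the poles at $-k_\alpha$. We lower the part of the contour with $|{\rm Re}\,\zeta-k_0|\le k_0/2$ to the height $\eta=\max(\kappa_2/L,\,4c_0/k_0)$. On the rest of the contour the gaussian is exponentially small and the other factors are polynomially bounded. On the lowered part,
\begin{equation}
|\delta_L(t+i\eta)|=e^{L^2\eta^2/2}\delta_L(t)\lesssim\delta_L(t),
\end{equation}
provided only that $L/k_0$ is bounded. This is why the window can be narrower than the distance from the contour to the real axis.

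By eq.~(\ref{weyl}) and the orthonormality of the kernels $\psi_\alpha(q_2)\psi_\alpha(q_1)$, the denominator of ${\cal E}_\sigma^2$ is asymptotic to $\sqrt\pi L/Vk_0$. Replacing $(\zeta/k)^{1/2}$ by $\zeta/k$ causes a relative error $O(1/k_0L)$. For $\sigma=0$ and $L\le k_0$, Minkowski's inequality and eqs.~(\ref{green},\ref{mean}) then give
\begin{equation}
{\cal E}_0\lesssim L/k_0+(L/k_0)^{1/2}k_0^{-1/4}+(k_0L)^{-1/2},
\end{equation}
which implies eq.~(\ref{resA}).

For $L=\tau k_0$, only $|{\rm Re}\,\zeta-k_0|\le2$ matters. There $\zeta^2+\mu=(\zeta+\mu/2k_0)^2+O(1/k_0)$, so by the resolvent identity $G_\mu$ can be replaced by $G$ evaluated at $\zeta+\mu/2k_0$. Eq.~(\ref{greenmu}) now gives, in mean square,
\begin{equation}
\overline C{}^{\,\sigma}_L(q_2,q_1|k)=C_L(q_2,q_1|k+D)+o(1),\qquad D=(\mu-\sigma)/2k_0 .
\label{shifted}
\end{equation}
Each level in the interval contributes to the numerator and denominator of ${\cal E}_\sigma^2$ in the ratio
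\begin{equation}
\frac{\int dt\,[\delta_L(t+D)-\delta_L(t)]^2}{\int dt\,\delta_L(t)^2}=2\big(1-e^{-L^2D^2/4}\big),
\end{equation}
apart from levels near the ends, which are a vanishing fraction by eq.~(\ref{weyl}). This proves eq.~(\ref{resB}).

To see what these results mean, let us look at some special cases. First take $K=-1$. Then $v=0$ and $V=4\pi(g-1)$, so $\mu=1/4$. The corrected wave number $k-1/8k$ is the expansion of $(k^2-1/4)^{1/2}$, in agreement with Selberg's exact theory \cite{selberg}.

Next, suppose that the curvature is not constant. If $v$ vanished identically, eq.~(\ref{ode}) would give $NK=0$ at every point and in every direction. Therefore $\mu>\pi(g-1)/V$. The mean spacing in energy is $4\pi/V$, so the uncorrected sum places the levels too low by more than $(g-1)/4$ spacings, however high the energy. At the Heisenberg length $\tau=V$, eq.~(\ref{resB}) gives
\begin{equation}
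\lim{\cal E}_0^2\ge2\big(1-e^{-\pi^2(g-1)^2/16}\big)>0.9
\end{equation}
on every surface of our class, while $\lim{\cal E}_\mu=0$.

As a last example, we consider individual eigenfunctions. Fix $d>0$, and call a level in $[k_0,k_0+1]$ isolated if no other level lies within $d/k_0$ of it. With $L=\tau k_0$ we have
\begin{equation}
\limsup_{k_0\to\infty}\frac1{k_0}\sum_{\rm isolated}
\Big\|\frac{Vk_\alpha}{\sqrt{2\pi}L}\,\overline C{}^{\,\mu}_L(q_2,q_1|k_\alpha)-\psi_\alpha(q_2)\psi_\alpha(q_1)\Big\|^2
\le\frac V\pi\sum_{n\ge1}e^{-n^2\tau^2d^2}.
\label{single}
\end{equation}
To verify this, note that the derivation of eq.~(\ref{shifted}) bounds $\|\overline C{}^{\,\mu}_L-C_L\|$ at each $k$ by $\int dt\,\delta_{L/2}(t-k)F(t)$, with $\int F^2\to0$. Summed over isolated levels, $\delta_{L/2}(t-k_\alpha)$ is $O(k_0)$. By the Schwarz inequality we may therefore replace $\overline C{}^{\,\mu}_L$ by $C_L$ in eq.~(\ref{single}). The squared norm then equals $\sum_{\alpha'\ne\alpha}e^{-L^2(k_\alpha-k_{\alpha'})^2}$. For a given $\alpha'$, the $n$th isolated level on either side is at least $nd/k_0$ away, and summing over $\alpha'$ with eq.~(\ref{weyl}) gives the result. Its right-hand side can be made as small as we like by increasing $\tau$. The corrected classical sum thus reproduces the product $\psi_\alpha(q_2)\psi_\alpha(q_1)$ for a single state, in mean square over the isolated levels. Random-matrix statistics would make most levels isolated for small $d$, but we do not prove that.

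Finally, we note the limits of the argument. It concerns the two-point function, and does not establish that eigenfunctions are gaussian. It does not cover billiard walls or magnetic fields. It also relies on having two degrees of freedom. A single stretching factor then fixes both the number of arcs and the gain from each in eq.~(\ref{gain}), and the mean level spacing is of the same order as $w$.

\end{document}
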